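# Stable Maps and the Size of Minimal Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use genus zero stable maps to bound the orbifold cohomology of a minimal model by that of any other model. In every dimension, this gives a topological bound on the length of a minimal model program whose terms have quotient singularities.

## 0. Introduction

Let $X$ be a complex projective manifold. In [BM], Behrend and Manin showed how stacks of stable maps produce correspondences acting on the cohomology of $X$. The rational curves which these stacks parametrize also drive the minimal model program of $X$. One would therefore like to know whether the finite dimension of $H^*(X)$ limits the length of that program and the singularities it creates.

For threefolds there are bounds of this kind, obtained from the classification of terminal singularities; see [CH] and [CZ]. In higher dimension, termination is known for big boundaries [Ha], and there are effective results in dimension at most five [HLZ]. We give bounds in all dimensions, depending only on Betti numbers, for models with quotient singularities.

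Call a quasi-projective variety with quotient singularities an *orbifold*. Let $b(X)$ be the dimension of its orbifold cohomology, and $h^\ell(X)$ the dimension of the part of Hodge type $(p,q)$ with $p-q=\ell$ (Definition 1.1). For smooth $X$, the number $b(X)$ is the sum of the Betti numbers.

**Theorem A.** *Let $X$ and $Y$ be orbifolds, projective over a quasi-projective variety $S$ and birational over $S$. Suppose that $Y$ has canonical singularities and that $K_Y$ is nef over $S$. Then $h^\ell(Y)\le h^\ell(X)$ for all $\ell$.*

**Theorem B.** *Let $X$ be a projective manifold of dimension $n$, and $b=b(X)$.*

1. *Let $X=X_0\dashrightarrow\dots\dashrightarrow X_k$ be any sequence of $K$-negative flips and divisorial contractions in which all $X_i$ are orbifolds. Then $b(X_0)\ge\dots\ge b(X_k)$ and $k<(2nb^2)^{b-1}$.*
2. *Let $Y$ be one of these $X_i$, or any projective orbifold birational to $X$ with canonical singularities and $K_Y$ nef. At every point of $Y$, the index of $K_Y$ is at most $b$ and the local group has order at most $n!\,J(n)\,b$, where $J(n)$ is Jordan's constant.*

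**Theorem C.** *Let $G\subset GL_n(\mathbb C)$ be a finite group whose nontrivial elements have age at least one, for example a finite subgroup of $SL_n(\mathbb C)$. The even Betti numbers of any projective resolution of $\mathbb C^n/G$ add up to at least the number of conjugacy classes of $G$.*

For crepant resolutions, equality in Theorem C is Batyrev's McKay correspondence [B]. The inequality applies also when no crepant resolution exists.

The proof of Theorem A has three steps.

A. We construct a smooth stack with a $\mathbb G_m$-action whose two extreme fixed components are $Y$ and $X$. This is a birational cobordism in the sense of [Wl].

B. We show that equivariant quantum multiplication by an ample class has a single eigenvalue on the part of the cohomology coming from $Y$. This uses both hypotheses on $Y$.

C. We compute this eigenvalue on a general orbit and find that it is a quadratic irrationality. Its Galois conjugate has the same multiplicity, and belongs to the part coming from $X$.

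Several ideas are borrowed. Iritani [I] compares birational manifolds through the equivariant quantum cohomology of a variety containing them as fixed components. That a nef canonical class forces a single eigenvalue is a basic point of [KKPY]. The localization argument in Step B is Givental's [G], in the form developed in [Br] and [CCIT]. Wang [Wa] asked whether smooth minimal models minimize cohomology. When $X$ and $Y$ are smooth, Theorem A is close to [I] and [KKPY], and we make no claim of novelty for that case. Our contribution is the relative theorem for singular models, together with Theorems B and C. For another recent use of stable maps along the threefold program, see [Wu].

These results fall short of the statement one would like, namely that every program with scaling on $X$ has at most $b(X)$ steps. Our bound is exponential, and in general a program does not stay among orbifolds. Section 7 shows that two natural ways of removing this restriction fail. In particular, the correspondence between quantum eigenvalues and steps of the program, found for toric varieties in [GW], does not hold for all projective manifolds.

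Part I proves Theorem A. Part II contains the applications and the counterexamples. We work over $\mathbb C$, varieties are irreducible, cohomology has complex coefficients, and $T=\mathbb G_m$.

# Part I. Stable Maps to a Cobordism

## 1. Orbifolds

An orbifold $X$ is the coarse space of a unique smooth Deligne–Mumford stack $\mathcal X$ which is isomorphic to $X$ in codimension one. We call $\mathcal X$ the *canonical stack*. Every component of the inertia stack $I\mathcal X$ has an age. By the Reid–Tai criterion, $X$ has canonical singularities if and only if all components other than $\mathcal X$ have age at least one.

**Definition 1.1.** Put $H(X)=H^*(I\mathcal X)$. Let $H^\ell(X)$ be the sum of the pieces $I^{p,q}$, with $p-q=\ell$, of Deligne's splitting of the mixed Hodge structure. Put $h^\ell(X)=\dim H^\ell(X)$ and $b(X)=\dim H(X)$.

Pullback, proper pushforward and intersection with algebraic cycles preserve the grading by $\ell$. The same holds in equivariant cohomology, where the generator $\lambda$ of $H_T^*(\mathrm{pt})$ has $\ell=0$.

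We use the following case of Theorem 2.11 of [ER]. Suppose that an integral Artin stack of finite type has a good moduli space $Z$, and is Deligne–Mumford over a dense open $O\subset Z$. Then a canonical sequence of saturated blow-ups, trivial over $O$, turns it into a Deligne–Mumford stack whose coarse space is projective over $Z$.

**Lemma 1.2.** *Let $Z$ be a quasi-projective $T$-variety, and $O\subset Z$ a dense invariant open subset which is an orbifold. There is a smooth Deligne–Mumford stack $\mathcal W$ with a $T$-action, whose coarse space is equivariantly projective and birational over $Z$, and whose restriction to $O$ is the canonical stack.*

*Proof.* After a blow-up, we may assume that $Z\setminus O$ is the support of an invariant Cartier divisor $D$. Let $F$ be the frame bundle of the canonical stack of $O$. It is affine over $O$ and carries an action of $GL_m\times T$, where $m=\dim Z$.

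Choose a coherent equivariant subsheaf $\mathcal G$ of the direct image of $\mathcal O_F$ on $Z$ which generates this algebra over $O$. The $GL_m$-invariants of $\operatorname{Sym}\mathcal G$ are finitely generated by elements of positive degree. Their images are functions on $O$ with poles of bounded order along $D$. So for large $k$, the algebra $\mathcal B$ generated by $\mathcal G(-kD)$ satisfies $\mathcal B^{GL_m}=\mathcal O_Z$.

The stack $[\operatorname{Spec}\mathcal B/GL_m]$ has good moduli space $Z$ and is the canonical stack over $O$. Apply [ER], and then functorial resolution of singularities. Both procedures are canonical, hence $T$-equivariant, and neither changes anything over $O$. ∎

## 2. The Cobordism

For the rest of Part I, let $X,Y,S$ be as in Theorem A, and let $n=\dim Y$.

**Proposition 2.1.** *There is a smooth Deligne–Mumford stack $\mathcal W$ with a $T$-action, whose coarse space $W$ is a variety projective over $S$, with the following properties. The action on $S$ is trivial.*

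1. *It contains, as invariant open substacks, the total spaces of a line bundle on $\mathcal Y$ and of a line bundle on $\mathcal X$. Both bundles come from the coarse spaces, and $T$ scales their fibres with opposite weights $\pm1$.*
2. *Over a smooth affine variety $U$, open in both $X$ and $Y$, these total spaces glue to an open substack $U\times\mathbb P^1$.*
3. *There is a linearized line bundle $L$ on $W$, ample over $S$, whose weights along the zero sections $Y$ and $X$ are distinct and occur at no other fixed point.*

*Proof.* Choose normal projective compactifications $\bar X,\bar Y$ over a projective compactification $\bar S$.

Take complements of ample divisors in $\bar X$ and in $\bar Y$, both contained in the smooth open set common to $X$ and $Y$. Their intersection contains a nonempty open subset $U$ which is principal in both. Hence $U=\bar X\setminus D_X=\bar Y\setminus D_Y$ for effective very ample divisors $D_X,D_Y$. Define subspaces of $\mathcal O(U)$ by
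$$V_0=H^0(\bar Y,D_Y),\quad V_1=H^0(\bar Y,2D_Y),\quad V_{N-1}=H^0(\bar X,2D_X),\quad V_N=H^0(\bar X,D_X).$$
Here $N\ge4$ is so large that all four spaces lie in both $H^0(\bar Y,ND_Y)$ and $H^0(\bar X,ND_X)$.

Let $t$ be the coordinate on $T$. The functions in $\bigoplus V_jt^j$, together with the map to $\bar S$, embed $U\times T$ in the product of a projective space with $\bar S$. Let $\bar Z$ be the closure.

Consider the chart where a given $s\in V_0$ is nonzero. Its coordinate ring is generated by the $vt^j/s$ with $v\in V_j$. Since $V_j\subset H^0(\bar Y,(j+1)D_Y)$, these lie in
$$\bigoplus_{j\ge0}\Gamma\bigl(\bar Y_s,\mathcal O(jD_Y)\bigr)t^j,$$
and those with $j=0,1$ already generate this ring. So these charts form the total space of $\mathcal O(-D_Y)$. Symmetrically, the charts given by $V_N$ form the total space of $\mathcal O(-D_X)$. Over $U$ the two total spaces glue to $U\times\mathbb P^1$.

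Restrict to $S$ and apply Lemma 1.2, taking for $O$ the union of the two total spaces. This gives (1) and (2).

For (3), embed $W$ equivariantly in $\mathbb P(V)\times S$ so that it spans $\mathbb P(V)$, and take $L=\mathcal O(1)$. The points having a nonzero coordinate of lowest weight form a dense open set, which retracts onto the fixed locus of lowest weight. That locus is therefore irreducible, and it contains one of the two limits of a general point. So it is one of the two zero sections. The highest weight gives the other. ∎

Let $\eta=c_1^T(L)$. Its restrictions to points of $Y$ and of $X$ are distinct multiples $\eta_0$ and $\eta_\infty$ of $\lambda$.

## 3. The Quantum Operator

Let $\mathcal K_{m,d}$ be the stack of twisted stable maps to $\mathcal W$ of genus zero, with $m$ markings and $L$-degree $d$, whose image lies in a fibre over $S$. It is proper over $S$ [AV] and has an equivariant virtual class [AGV]. In particular, its evaluation maps are proper.

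We write $\langle a_1,\dots,a_{m-1},\ast\rangle_d$ for the class obtained by pulling back the $a_i$, capping with the virtual class and pushing forward along the last evaluation. We normalize as in Section 6 of [AGV]: the band is inverted, and the class is multiplied by the order of the last marking. The symbol $\psi$ denotes a cotangent class on the coarse curve.

Put $V=H_T^*(I\mathcal W)\otimes_{\mathbb C[\lambda]}\mathbb C(\lambda)$, with its grading $V=\bigoplus V^\ell$. Define
$$A(a)=\eta\cup a+\sum_{d>0}d\,Q^d\langle a,\ast\rangle_d,\qquad M(a)=a+\sum_{d>0}Q^d\Bigl\langle a,\frac{\ast}{z-\psi}\Bigr\rangle_d .$$
Thus $A$ is quantum multiplication by $\eta$. Both operators preserve $\ell$.

The divisor equation and the topological recursion relation [G], [T] are identities of cycles on the stacks of maps, so they hold over $S$. With $\partial=Q\,\partial/\partial Q$, they give the usual formula
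$$M\circ(z\partial+A)=(z\partial+\eta\,\cup)\circ M. \tag{3.1}$$
By virtual localization [GP], [CKL], the coefficients of $M$ are rational functions of $z$. We shall expand them at $z=0$.

**Lemma 3.1.** *The characteristic polynomial $\chi^\ell(x)$ of $A$ on $V^\ell$ has coefficients in $\mathbb C[\lambda][[Q]]$. Modulo $Q$, its roots $\eta_0$ and $\eta_\infty$ have multiplicities $h^\ell(Y)$ and $h^\ell(X)$.*

*Proof.* The coefficients of $A$ preserve the image of $H_T^*(I\mathcal W)$ in $V$, which is a free $\mathbb C[\lambda]$-module of finite rank. This proves the first claim.

By localization, $V$ is the sum of the spaces $H^*(F)\otimes\mathbb C(\lambda)$ over the fixed components $F$ of $I\mathcal W$. On each of them, $\eta$ acts by its weight plus a nilpotent operator. By Proposition 2.1, the components with weight $\eta_0$ make up $I\mathcal Y$, and those with weight $\eta_\infty$ make up $I\mathcal X$. ∎

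## 4. The Source

Let $\rho:V\to H(Y)\otimes\mathbb C(\lambda)$ be restriction. It is surjective. The order of the pole of $\rho M$ at $z=0$ may grow with the power of $Q$. The next proposition says that one scalar exponential accounts for all of this growth.

**Proposition 4.1.** *There is an $s\in Q\,\mathbb C(\lambda)[[Q]]$ such that $R=e^{s/z}\rho M$ maps $V$ into $z^{-n}H(Y)\otimes\mathbb C(\lambda)[[Q,z]]$.*

*Proof.* We localize, choose $s$ by means of the string equation, and count dimensions.

*Step 1 (Localization).* Let $N$ be the normal bundle of $\mathcal Y$. Call a $T$-fixed stable map a *leg* if its last marking maps to $\mathcal Y$ but lies on a component which does not map into $\mathcal Y$. That component covers the closure of a fibre of $N$. Hence the class $\psi$ at the marking is a nonzero multiple of $\lambda$ plus a nilpotent class.

Let the superscript "leg" denote the contribution of the legs to the localization formula. For $a\in V$, define power series in $w$ by
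$$t(w)=\sum_{d>0}Q^d\rho\Bigl\langle\frac{\ast}{-w-\psi}\Bigr\rangle^{\rm leg}_d,\qquad g(w)=\rho(a)+\sum_{d>0}Q^d\rho\Bigl\langle a,\frac{\ast}{-w-\psi}\Bigr\rangle^{\rm leg}_d .$$
The series $t$ does not depend on $a$ and vanishes modulo $Q$. Its coefficients are algebraic classes, so they have even degree.

The term $\rho(a)$ and the legs together contribute $g(-z)$ to $\rho M(a)$. Any other fixed map which contributes has its last marking on a maximal connected subcurve $C_0$ mapping into $\mathcal Y$. The rest of the curve consists of legs attached to $C_0$. The first marking lies either on $C_0$ or on one of these legs.

Smoothing an attaching node has nonzero weight, so these nodes persist on the fixed locus. The normalization sequence at the nodes factors the virtual class and the virtual normal bundle. A node of order $r$ contributes $r/(-\psi_{\rm leg}-\psi_{C_0})$, and the factor $r$ is the one built into our brackets. Summing over all fixed loci gives $\rho M(a)=\Phi(t,g)$, where
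$$\Phi(t,g)=g(-z)+\sum_{(k,d)\ne(0,0)}\frac{Q^d}{k!}\Bigl\langle g(\psi),\underbrace{t(\psi),\dots,t(\psi)}_k,\frac{\ast}{z-\psi}\Bigr\rangle^N_d. \tag{4.1}$$
The brackets $\langle\ \rangle^N$ are those of $\mathcal Y$ over $S$, with the virtual class divided by $e_T(R\pi_*f^*N)$ and the output multiplied by $e_T(N)$. The torus acts trivially on the stacks of maps to $\mathcal Y$, so the classes $\psi$ in (4.1) are nilpotent.

*Step 2 (The string equation).* Let $[\ ]_+$ discard negative powers of $w$. For a formal variable $s$, put
$$t_s(w)=w+\bigl[e^{-s/w}(t(w)-w)\bigr]_+,\qquad g_s(w)=\bigl[e^{-s/w}g(w)\bigr]_+ .$$
Then $\partial_st_s=1-[t_s/w]_+$ and $\partial_sg_s=-[g_s/w]_+$.

Differentiate $\Phi(t_s,g_s)$ with respect to $s$, and remove the inserted unit by the string equation. The terms which lower a power of $\psi$ in $t_s$ or $g_s$ cancel. What remains of the sum in (4.1) is $z^{-1}$ times that sum, together with the exceptional term
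$$\Bigl\langle g_s(\psi),1,\frac{\ast}{z-\psi}\Bigr\rangle_0^N=\frac{g_s(0)}z.$$
Moreover, $\partial_sg_s(-z)=(g_s(-z)-g_s(0))/z$. Therefore $\partial_s\Phi(t_s,g_s)=z^{-1}\Phi(t_s,g_s)$, and so
$$\Phi(t_s,g_s)=e^{s/z}\rho M(a). \tag{4.2}$$

Write $t=\sum t_jw^j$. Then $t_s(0)=s+\sum_j(-s)^jt_j/j!$. Since $t\equiv0$ modulo $Q$, there is a unique $s\in Q\,\mathbb C(\lambda)[[Q]]$ for which the component of $t_s(0)$ in $H^0(\mathcal Y)$ vanishes. Fix this $s$.

*Step 3 (Dimensions).* Consider a term $\gamma\psi^j$ of $t_s(\psi)$, where $\gamma$ has complex degree $c$ and lies on a component of age $\alpha$. We claim that
$$c+j+\alpha\ge1. \tag{4.3}$$
On twisted components this holds because $Y$ is canonical. On the untwisted component, $c$ is an integer, and the term with $c=j=0$ has been removed.

The stack of maps to $\mathcal Y$ of class $\beta$, with $k+2$ markings of ages $\alpha_i$, has virtual dimension
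$$n-1+k-K_Y\cdot\beta-\sum\alpha_i .$$
Since $\beta$ is contracted in $S$, we have $K_Y\cdot\beta\ge0$. By (4.3), capping with the $k$ insertions $t_s(\psi)$ leaves classes of dimension at most $n-1$. Neither $g_s(\psi)$ nor the twisting class raises dimension. Hence $\psi^n$ at the last marking kills every term, and the left side of (4.2) has a pole of order at most $n$. ∎

Let $K=\mathbb C(\lambda)((Q))$ and $\xi=\eta_0-\partial s$.

**Corollary 4.2.** *For every $\ell$, the element $\xi$ is a root of $\chi^\ell$ of multiplicity exactly $h^\ell(Y)$. No other root of $\chi^\ell$ is congruent to $\eta_0$ modulo $Q$.*

*Proof.* Write $\rho(\eta)=\eta_0+\bar\eta$, so that $\bar\eta^{\,n+1}=0$. By (3.1),
$$R\circ(z\partial+A-\xi)=(z\partial+\bar\eta)\circ R. \tag{4.4}$$
Let $\Lambda=R(V^\ell\otimes K[[z]])$. By Proposition 4.1, it is a submodule of $z^{-n}H^\ell(Y)\otimes K[[z]]$. It has full rank, because $R\equiv\rho$ modulo $Q$. So $\Lambda/z\Lambda$ is a quotient of $V^\ell\otimes K$ of dimension $h^\ell(Y)$.

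By (4.4), the operator $A-\xi$ descends to this quotient, where it is induced by $z\partial+\bar\eta$. For large $m$,
$$(z\partial+\bar\eta)^m\Lambda\subset z^{m-2n}H^\ell(Y)\otimes K[[z]]\subset z\Lambda .$$
Thus $A-\xi$ is nilpotent on $\Lambda/z\Lambda$, and $\xi$ has multiplicity at least $h^\ell(Y)$. As $\xi\equiv\eta_0$ modulo $Q$, Lemma 3.1 gives the rest. ∎

## 5. The General Orbit

**Lemma 5.1.** *No rational curve in $Y$ which is contracted in $S$ passes through a very general point.*

*Proof.* Such curves form countably many families, so otherwise one family would cover $Y$. On a resolution $\tilde Y$, its general member is free and has $K_{\tilde Y}$-degree at most $-2$. But $K_{\tilde Y}$ is the sum of the pullback of $K_Y$ and an effective divisor, so this degree is nonnegative. ∎

Fix a very general $u\in U$. Let $C=\{u\}\times\mathbb P^1\subset\mathcal W$ and $e=\deg L|_C$.

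**Proposition 5.2.** *The polynomial $\Pi(x)=(x-\eta_0)(x-\eta_\infty)-e^2Q^e$ divides the characteristic polynomial of $A$ on $V$.*

*Proof.* Suppose that a component of a stable map in $\mathcal K_{2,d}$ meets $C$. Its part in $U\times\mathbb P^1$ projects to $U$, and by Lemma 5.1 the image is the point $u$. So the component maps into $C$. By connectedness, so does the whole curve.

The maps with image in $U\times\mathbb P^1$ form an open substack of $\mathcal K_{2,d}$. Since $U$ is affine, this substack is $U\times\overline M_{0,2}(\mathbb P^1,d/e)$, with the product virtual class; it is empty unless $e$ divides $d$. The image of its complement under the last evaluation is closed and misses $C$.

Hence the restriction map $V\to H_T^*(C)\otimes\mathbb C(\lambda)$ intertwines $A$ with quantum multiplication by $\eta|_C$ on $\mathbb P^1$, the Novikov variable being $Q^e$. This restriction is surjective by localization.

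In the equivariant quantum cohomology of $\mathbb P^1$, the product of the classes of the two fixed points is $Q^e$. These classes are $(\eta-\eta_0)/e$ and $(\eta-\eta_\infty)/e$. So the characteristic polynomial on the quotient is $\Pi$. ∎

*Proof of Theorem A.* We have $\eta_\infty-\eta_0=\pm e\lambda$, so the discriminant of $\Pi$ is $e^2(\lambda^2+4Q^e)$. This is a squarefree nonunit of the factorial ring $\mathbb C[[\lambda,Q]]$. Therefore $\Pi$ is irreducible over the fraction field of $\mathbb C[\lambda][[Q]]$.

Over $\mathbb C(\lambda)[[Q]]$, on the other hand, $\Pi$ has two roots $\xi_0$ and $\xi_\infty$, congruent modulo $Q$ to $\eta_0$ and $\eta_\infty$. By Proposition 5.2 and Corollary 4.2, $\xi_0=\xi$.

By Lemma 3.1, the polynomial $\chi^\ell$ has coefficients in $\mathbb C[\lambda][[Q]]$. So the conjugate elements $\xi_0$ and $\xi_\infty$ occur in it with the same multiplicity. The multiplicity of $\xi_0$ is $h^\ell(Y)$, by Corollary 4.2. That of $\xi_\infty$ is at most $h^\ell(X)$, by Lemma 3.1. ∎

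# Part II. Minimal Models

## 6. Bounds

*Proof of Theorem C.* The hypothesis excludes reflections. So $Y=\mathbb C^n/G$ has canonical stack $[\mathbb C^n/G]$ and canonical singularities. The inertia stack has one component for each conjugacy class, and each component has the cohomology of a point.

Apply Theorem A with $S=Y$ and $\ell=0$. The cohomology of a resolution $X$ is pure, since $X$ is smooth and retracts onto the projective fibre over the origin. So the part with $\ell=0$ lies in even degree. ∎

**Lemma 6.1.** *Let $Y$ be an orbifold of dimension $n$. Every age of $Y$ has denominator at most $b(Y)$. At every point, the index of $K_Y$ is at most $b(Y)$ and the local group has order at most $n!\,J(n)\,b(Y)$.*

*Proof.* The stack $I\mathcal Y$ has at most $b(Y)$ components. On each of them, the eigenvalues of the automorphism on the tangent space are constant as a multiset.

Let $g$ belong to a local group, and let $m$ be the order of $\det g=\exp(2\pi i\operatorname{age}g)$. The powers of $g$ meet at least $m$ components, so $m\le b(Y)$. This bounds the denominators. It also bounds the local index, which is the order of the cyclic group of determinants.

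An abelian subgroup of the local group can be diagonalized, and at most $n!$ of its elements share a multiset of eigenvalues. Its order is therefore at most $n!\,b(Y)$. By Jordan's theorem, some abelian subgroup has index at most $J(n)$. ∎

For a projective orbifold $Y$, put
$$P_Y(t)=\sum_F\sum_j\dim H^j(F)\,t^{\,j+2\operatorname{age}F},$$
where $F$ runs over the components of $I\mathcal Y$.

Take a log resolution of $Y$ with a simple normal crossing divisor $\sum E_j$ containing the exceptional locus. Let $a_j$ be the log discrepancy of $E_j$. Yasuda's theorem [Y], which extends [B], states that
$$P_Y(t)=\sum_Jp(E_J^\circ;t)\prod_{j\in J}\frac{t^2-1}{t^{2a_j}-1}. \tag{6.1}$$
Here the $E_J^\circ$ are the open strata and $p$ is the virtual Poincaré polynomial.

*Proof of Theorem B.* All the $X_i$ have terminal singularities. For a flip $X_i\to S\leftarrow X_{i+1}$, the class $K_{X_{i+1}}$ is ample over $S$. For a divisorial contraction, take $S=X_{i+1}$. In both cases Theorem A gives $b(X_{i+1})\le b(X_i)$.

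Compute (6.1) for $X_i$ and $X_{i+1}$ on a common resolution. No log discrepancy decreases, and at least one increases ([KM], Lemma 3.38). For large real $t$, the value $p(E_J^\circ;t)$ is positive for every nonempty stratum. Hence $P_{X_{i+1}}(t)<P_{X_i}(t)$ for large $t$. The polynomials $P_{X_0},\dots,P_{X_k}$ are therefore distinct.

Each of them is the sum of $1$ and at most $b-1$ monomials with coefficient one. By Lemma 6.1, the exponents of these monomials are rational numbers in $(0,2n]$ with denominator at most $b$. There are at most $nb(b+1)$ such numbers. Consequently
$$k+1\le\bigl(nb(b+1)+1\bigr)^{b-1}\le(2nb^2)^{b-1},$$
which proves (1).

In (2) we have $b(Y)\le b$, either by (1) or by Theorem A with $S$ a point. Now apply Lemma 6.1. ∎

## 7. Beyond Quotient Singularities

For general terminal singularities, one might try to replace orbifold cohomology by intersection cohomology. Theorem A then becomes false.

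**Example 7.1.** Let $F$ be a smooth cubic fourfold, and $S$ the affine cone over $F\times\mathbb P^1$. The total space of $\mathcal O(-1,-1)$ on $F\times\mathbb P^1$ has two contractions over $S$. Collapsing $\mathbb P^1$ gives the total space $X$ of $\mathcal O_F(-1)^{\oplus2}$. Collapsing $F$ gives a locally trivial bundle $Y\to\mathbb P^1$ whose fibre is the cone over $F$.

The variety $Y$ is terminal and Gorenstein. The class $K_X$ has degree $-1$ on lines in $F$, and $K_Y$ has degree $1$ on the curve of vertices. So $X\dashrightarrow Y$ is a flip.

The intersection cohomology of the cone is the primitive cohomology of $F$. It has dimension $1+22$ and lies in even degrees. Thus $\dim IH^*(Y)=46$, while $b(X)=27$.

One might also try to match the steps of the program with the eigenvalues of quantum multiplication. Let $\omega$ be an ample class, and weight curves of class $\beta$ by $q^{\omega\cdot\beta}$. The *singular times* are the values of $t$ at which the ample model of $\omega+tK_X$ changes. For toric varieties, [GW] relates them to the $q$-adic valuations of the eigenvalues of quantum multiplication. In general there are further eigenvalues.

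**Proposition 7.2.** *There is a polarized rational sixfold whose only singular time in $[0,2]$ is $1/3$, and for which $c_1\star$ has an eigenvalue of valuation $1$.*

*Proof.* Let $E=F\times\mathbb P^1$, where $F$ is now a four-dimensional quadric. Denote the hyperplane classes of the two factors by $h$ and $h'$. Let $X$ be the projective completion of the line bundle $\mathcal O(-h-h')$ on $E$, with zero section $i:E\to X$ and infinity section $D$. The divisor $D$ is semiample and contracts exactly $E$. We have $i^*c_1(X)=3h+h'$. Take $\omega=h+h'+mD$ with $m$ large.

At time $1/3$, the program contracts $E$ onto $\mathbb P^1$, giving a variety $Y$. For $t\ge1/3$, the direct image of $\omega+tK_X$ on $Y$ pulls back to $\omega+tK_X-(3t-1)E$. This class restricts to $2th'$ on $E$. So for large $m$, the direct image is ample for all $t\in[1/3,2]$. This proves the claim about singular times.

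Let $A_0$ be the part of $c_1\star$ coming from curves with $D\cdot\beta=0$, that is, from curves in $E$. Let $\gamma\ne0$ be a primitive class in $H^4(F)$, so that $h\gamma=0$. Put $a=i_*\gamma$ and $a'=i_*(\gamma h')$. Then
$$c_1\cup a=a',\qquad c_1\cup a'=0,\qquad i^*a=-\gamma h',\qquad i^*a'=0 .$$
In particular, $A_0a'=0$.

A reflection of the quadric acts on $X$ and changes the sign of $\gamma$. So the quantum corrections to $A_0a$ lie in $i_*(\gamma\cdot H^*(\mathbb P^1))$. Comparing degrees, only classes with $c_1\cdot\beta=1$ can contribute, and the only such class in $E$ is the line in the $\mathbb P^1$ direction. These lines are unobstructed and are parametrized by $F$. Their contribution is $-qa$. Hence $A_0a=a'-qa$, and the nonzero vector $a-a'/q$ is an eigenvector of $A_0$ with eigenvalue $-q$.

The operator $A_0$ does not depend on $m$, and $c_1\star\equiv A_0$ modulo $q^m$. By continuity of the roots of the characteristic polynomial, $c_1\star$ has an eigenvalue of valuation $1$ when $m$ is large. ∎

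**Question 7.3.** Is every singular time the valuation of an eigenvalue of $c_1\star$? Proposition 7.2 does not exclude this. A positive answer would bound the number of singular times by $b(X)$, with no condition on the singularities.
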